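\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\metric}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ree}{Re}
\renewcommand{\bar}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Infinity-harmonic functions and two-point comparison with Aronsson's solution}
\author{Claude}
\date{Autonomous unpublished manuscript}
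\maketitle

\begin{abstract}
Xu recently proved that planar $\infty$-harmonic functions are $C^{1,1/3}$, by way of a structure theory for inverse mean curvature flow. We give a short proof based on classical elliptic theory. The method also yields:
\begin{itemize}[nosep]
\item The interior estimate $\|u\|_{C^{1,1/3}(B(1))}\leq C\|u\|_{L^\infty(B(2))}$.
\item The analogous estimate for planar $p$-harmonic functions with $p\geq2$, at the optimal exponent and with a constant independent of $p$.
\end{itemize}
We fit a regularized copy of Aronsson's solution $|x|^{4/3}-|y|^{4/3}$ to the gradient of a given solution at two points. A winding number count shows that this copy cannot be much steeper than the given solution.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A continuous function $u$ is called $\infty$-harmonic if it satisfies
\begin{equation}\label{eq-intro:main}
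\Delta_\infty u:=\D^2u(\D u,\D u)=0
\end{equation}
in the viscosity sense. This equation is the limit, as $p\to\infty$, of the $p$-Laplace equation $\operatorname{div}(|\D u|^{p-2}\D u)=0$, whose weak solutions are called $p$-harmonic. Aronsson \cite{Aronsson_1967} introduced \eqref{eq-intro:main} in the study of optimal Lipschitz extensions, and Jensen \cite{Jensen_1993} proved that viscosity solutions are determined by their boundary values.

Only one second derivative of $u$ enters \eqref{eq-intro:main}, and solutions need not be smooth. Aronsson's example \cite{Aronsson_1984}
\begin{equation}\label{eq-intro:aronsson}
U=\frac34\big(|x|^{4/3}-|y|^{4/3}\big)
\end{equation}
shows that $C^{1,1/3}$ is the most one can hope for. In the plane, Savin \cite{Savin_2005} obtained $C^1$ regularity, and Evans-Savin \cite{Evans-Savin_2008} obtained $C^{1,\alpha}$ regularity for a small $\alpha>0$. Sobolev estimates for $|\D u|$ are due to Koch-Zhang-Zhou \cite{Koch-Zhang-Zhou_2019}. Brustad \cite{Brustad_2026} reached the exponent $1/3$ when $\D u$ is nonvanishing and has a Lipschitz inverse. The general case was settled by Xu \cite[Theorem 1.1]{Xu_2026}:

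\begin{theorem}\label{thm-intro:reg}
Every $\infty$-harmonic function in a domain $\Omega\subset\RR^2$ belongs to $C^{1,1/3}_{\loc}(\Omega)$.
\end{theorem}

The proof in \cite{Xu_2026}, the only one known to us, is long. It passes to the limit in the duality between $p$- and $q$-harmonic functions, and arrives at piecewise weak solutions of inverse mean curvature flow. It then derives a heat equation for their support functions, and uses Sturmian theory to estimate almost linear solutions. Critical points of $u$ are treated separately, by showing that they are isolated and classifying the blow-ups.

Our purpose is to prove Theorem \ref{thm-intro:reg} without any of these steps. The argument does not distinguish critical points from regular ones, and does not use the results of \cite{Evans-Savin_2008, Savin_2005}. It gives the following stronger statement, in which $[\,\cdot\,]_{\alpha,E}$ is the $\alpha$-H\"older seminorm on $E$, and $B(r)$ is the disk of radius $r$ about the origin.

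\begin{theorem}\label{thm-intro:est}
There is an absolute constant $C$ with the following property. If $u$ is bounded and $\infty$-harmonic in $B(2)\subset\RR^2$, and $M=\osc_{B(2)}u$, then $u\in C^1(B(1))$ and
\begin{equation}\label{eq-intro:est}
\sup_{B(1)}|\D u|+[\D u]_{1/3,B(1)}\leq CM,\qquad\big[|\D u|^2\big]_{2/3,B(1)}\leq CM^2.
\end{equation}
\end{theorem}

The first estimate was posed as a question in \cite[Remark 1.5(i)]{Xu_2026}. For exponents strictly below $1/3$, Sobral-Teixeira-Urbano \cite{Sobral-Teixeira-Urbano_2026} deduced it from Xu's results by compactness.

\vspace{3pt}

Let us describe the idea, treating \eqref{eq-intro:main} for the moment as if it were elliptic. The gradient of \eqref{eq-intro:aronsson} is determined by
\[\big(U_x^3,-U_y^3\big)=(x,y).\]
Translations, rotations and constant multiples of $U$ form a four-parameter family of solutions. Prescribing the gradient at two points $z_0,z_1$ imposes four conditions, and there is indeed a member $V$ of the family with $\D V=\D u$ at both points, provided $\D u(z_0)\ne\D u(z_1)$. Suppose $V$ were steeper than $u$ on a circle enclosing these points. Then $\D(V-u)$ would have winding number $-1$ on this circle, as $\D U$ does. On the other hand, $V-u$ solves a linear elliptic equation, so all of its critical points have negative index, and we have arranged two of them. This contradiction bounds the multiple of $U$ that occurs in $V$, and therefore
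\[|\D u(z_1)-\D u(z_0)|=|\D V(z_1)-\D V(z_0)|\leq C|z_1-z_0|^{1/3}.\]
To make this rigorous we work with the elliptic equation
\begin{equation}\label{eq-intro:regularized}
\Delta_\infty v+\epsilon\Delta v=0.
\end{equation}
It is still rotation invariant, and it has an exact counterpart of $U$, obtained by replacing the cube $t^3$ with $t^3+3\epsilon t$.

Several ingredients have precedents. The regularization \eqref{eq-intro:regularized} is standard, see for example \cite{Evans-Smart_2011, Koch-Zhang-Zhou_2019}. The count of critical points is classical \cite{Alessandrini-Magnanini_1992, Hartman-Wintner_1953}. Deriving an interior estimate from contact with an explicit saddle-shaped solution is the idea of Finn-Osserman \cite{Finn-Osserman_1964}, who bounded the curvature of minimal graphs using Scherk's surface. We replace their contact at one point by matching gradients at two points. The closest recent work is that of Katgi \cite{Katgi_2026}, who proves the sharp gradient regularity for the planar orthotropic $p$-Laplace equation through a two-point estimate for a regularized equation. There, too, an angle is chosen to make a nonlinear increment of the gradient parallel to a given vector, and the ratio of the two is then bounded. In \cite{Katgi_2026} the angle mixes the gradient with the flux, and the bound comes from a Caccioppoli inequality. Here the angle is a rotation of the plane, and the bound is topological.

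\vspace{3pt}

The method applies to finite $p$ as well. For $p>2$, Iwaniec-Manfredi \cite{Iwaniec-Manfredi_1989} found that the optimal H\"older exponent for the gradient of planar $p$-harmonic functions is
\begin{equation}\label{eq-intro:gamma}
\gamma=\gamma(p)=\frac{p+\sqrt{p^2+12(p-1)}}{6(p-1)}>\frac13.
\end{equation}

\begin{theorem}\label{thm-intro:p}
There is an absolute constant $C$ such that, for all $p\in[2,\infty)$, every bounded $p$-harmonic function $u$ in $B(2)\subset\RR^2$ satisfies
\[\sup_{B(1)}|\D u|+[\D u]_{\gamma(p),B(1)}\leq C\osc_{B(2)}u.\]
\end{theorem}

In particular, these functions are $C^{1,1/3}$ uniformly in $p$, which answers \cite[Remark 1.5(iii)]{Xu_2026}. Interior estimates were obtained in \cite{Sobral-Teixeira-Urbano_2026} for exponents below $\gamma(p)$, with constants depending on $p$ and on the exponent. The endpoint was reached in \cite{near_2} for $p$ close to 2, in every dimension.

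\subsection{Structure of the paper; further remarks}

Section \ref{sec:prelim} states the classical results that we quote and derives two standard lemmas. Section \ref{sec:two} contains the two-point comparison, and Section \ref{sec:reg} completes the proofs of Theorems \ref{thm-intro:reg} and \ref{thm-intro:est}. Section \ref{sec:p} proves Theorem \ref{thm-intro:p}, and is not needed for the other two theorems.

\begin{remark} {\ }
\begin{enumerate}[label={(\roman*)}, topsep=1pt, itemsep=0pt]
\item The second estimate in \eqref{eq-intro:est} shows that $|\D u|$ is locally $C^{0,2/3}$ away from the critical points. This recovers \cite[Theorem 8.3]{Xu_2026}.
\item Rescaling \eqref{eq-intro:est} gives $[\D u]_{1/3,B(R)}\leq CR^{-4/3}\osc_{B(2R)}u$. So an $\infty$-harmonic function in $\RR^2$ with $\liminf_{R\to\infty}R^{-4/3}\osc_{B(R)}u=0$ is affine.
\item The theory in \cite{Xu_2026} has other consequences that we do not reprove. These include the description of critical points and of entire solutions \cite[Theorems 1.2, 1.3]{Xu_2026}, and the sharp dependence on the flatness parameter in \cite[Theorem 8.1]{Xu_2026}.
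\end{enumerate}
\end{remark}

\section{Preliminaries and notation}\label{sec:prelim}

We use the following notation:
\begin{itemize}[topsep=0.5ex, itemsep=-0.4ex]
\item $z=(x,y)$: a point of $\RR^2$, sometimes identified with $x+iy$.
\item $z^\perp=(-y,x)$.
\item $B(z,r)$: the open disk of radius $r$ about $z$.
\item $\deg(X,\p B)$: the winding number about $0$ of a continuous nonvanishing vector field $X$ along the positively oriented boundary of a disk $B$.
\item $C$: an absolute constant, which may change from line to line.
\end{itemize}
The index of an isolated zero of $X$ is the winding number of $X$ along a small circle about that zero. If $X$ is continuous on $\bar B$, has finitely many zeros, and has none on $\p B$, then their indices add up to $\deg(X,\p B)$.

\subsection{The regularized equation}

\begin{defn}\label{def-prelim:solutions}
A continuous function $u$ is $\infty$-harmonic if, for every $\varphi\in C^2$, we have $\Delta_\infty\varphi\geq0$ at the local maxima of $u-\varphi$ and $\Delta_\infty\varphi\leq0$ at the local minima.

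For $\epsilon>0$, an $\epsilon$-solution is a real analytic function $v$ satisfying
\begin{equation}\label{eq-prelim:eq}
\Delta_\infty v+\epsilon\Delta v=(v_x^2+\epsilon)v_{xx}+2v_xv_yv_{xy}+(v_y^2+\epsilon)v_{yy}=0.
\end{equation}
\end{defn}

Equation \eqref{eq-prelim:eq} reads $\tr\big(A_\epsilon(\D v)\D^2v\big)=0$, where $A_\epsilon(\xi)=\xi\otimes\xi+\epsilon I$ is positive definite. It is invariant under rigid motions of the plane. Moreover, if $v$ is an $\epsilon$-solution and $r,L>0$, then
\begin{equation}\label{eq-prelim:scaling}
z\mapsto\frac{v(z_0+rz)}{rL}\quad\text{is an $(\epsilon/L^2)$-solution.}
\end{equation}

The following are the only PDE results quoted in the proofs of Theorems \ref{thm-intro:reg} and \ref{thm-intro:est}.

\begin{theorem}\label{thm-prelim:classical}
Let $B\subset\RR^2$ be a disk.
\begin{enumerate}[label={(\roman*)}, nosep]
\item \textup{(Comparison \cite{Jensen_1993}; see \cite{Armstrong-Smart_2010} for a short proof.)} If $u_1,u_2\in C^0(\bar B)$ are $\infty$-harmonic in $B$, then $\max_{\bar B}|u_1-u_2|=\max_{\p B}|u_1-u_2|$.
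\item \textup{(Existence \cite[Theorems 12.7 and 6.17]{Gilbarg-Trudinger}.)} Let $A$ be a smooth map from $\RR^2$ to the positive definite symmetric $2\times2$ matrices. Let $g\in C^\infty(\p B)$ satisfy the bounded slope condition with constant $K$: for each $z_0\in\p B$ there are affine functions $\ell_\pm$ with $|\D\ell_\pm|\leq K$, $\ell_\pm(z_0)=g(z_0)$, and $\ell_-\leq g\leq\ell_+$ on $\p B$. Then there is $v\in C^\infty(B)\cap C^0(\bar B)$ with
\[\tr\big(A(\D v)\D^2v\big)=0\ \text{ and }\ |\D v|\leq K\ \text{ in }B,\qquad v=g\ \text{ on }\p B.\]
\item \textup{(Analyticity \cite{Hopf_1932, Morrey_1958}.)} If $A$ in (ii) is real analytic, then so is $v$ in $B$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lemma-prelim:approx}
If $u\in C^0(\bar B)$ is $\infty$-harmonic in a disk $B$, then $u$ is the uniform limit in $B$ of a sequence of $\epsilon_k$-solutions, for some $\epsilon_k>0$.
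\end{lemma}
\begin{proof}
We may assume $B=B(1)$. Given $\delta>0$, take $g\in C^\infty_c(\RR^2)$ with $|g-u|\leq\delta$ on $\p B$. For $z,z_0\in\p B$ we have $\frac12|z-z_0|^2=1-\metric{z}{z_0}$, so Taylor's formula gives
\[\big|g(z)-g(z_0)-\metric{\D g(z_0)}{z-z_0}\big|\leq\|\D^2g\|_{L^\infty}\big(1-\metric{z}{z_0}\big).\]
The right side is affine in $z$ and vanishes at $z_0$. Thus $g$ satisfies the bounded slope condition with some constant $K$. By Theorem \ref{thm-prelim:classical}(ii)(iii), for each $\epsilon>0$ there is a $K$-Lipschitz $\epsilon$-solution $v_\epsilon$ with boundary values $g$. Along a sequence $\epsilon\to0$, these converge uniformly on $\bar B$ to a function $u_g$.

The limit is $\infty$-harmonic. Indeed, let $u_g-\varphi$ have a local maximum at $z_*\in B$, which we make strict by adding $|z-z_*|^4$ to $\varphi$. Then $v_\epsilon-\varphi$ has local maxima at points $z_\epsilon\to z_*$. At $z_\epsilon$ we have $\D\varphi=\D v_\epsilon$ and $\D^2\varphi\geq\D^2v_\epsilon$, hence $\Delta_\infty\varphi+\epsilon\Delta\varphi\geq0$. So $\Delta_\infty\varphi(z_*)\geq0$. Minima are treated in the same way.

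Theorem \ref{thm-prelim:classical}(i) now gives $|u_g-u|\leq\delta$. Hence $|v_\epsilon-u|\leq2\delta$ in $B$ for some $\epsilon$.
\end{proof}

\subsection{Critical points of a difference of solutions}

The next lemma is a special case of known results \cite{Alessandrini-Magnanini_1992, Hartman-Wintner_1953}. Analyticity makes its proof elementary.

\begin{lemma}\label{lemma-prelim:index}
Let $v,V$ be $\epsilon$-solutions in a neighborhood of a closed disk $\bar B$, and set $w=V-v$. If $\D w\ne0$ everywhere on $\p B$, then $w$ has at most $-\deg(\D w,\p B)$ critical points in $B$.
\end{lemma}
\begin{proof}
It suffices to show that each critical point is isolated and has index at most $-1$. Place such a point at the origin. Since $w$ is analytic and nonconstant in $B$, its Taylor series has the form
\[w=w(0)+P+\text{(terms of degree $>n$)},\]
where $P\not\equiv0$ is a homogeneous polynomial of degree $n\geq2$. The equations for $v$ and $V$ give
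\[\tr\big(A_\epsilon(\D v)\D^2w\big)=\tr\Big(\big(A_\epsilon(\D v)-A_\epsilon(\D V)\big)\D^2V\Big)=O(|\D w|)=O(|z|^{n-1}).\]
Let $S$ be the positive square root of $A_\epsilon(\D v(0))$. The terms of degree $n-2$ in the last identity give $\tr(S^2\D^2P)=0$. So $Q(z)=P(Sz)$ is harmonic, that is, $Q=\Ree(cz^n)$ for a complex number $c\ne0$. Its gradient $\bar{ncz^{n-1}}$ vanishes only at $0$, with index $1-n$. The same is true of $\D P(z)=S^{-1}\D Q(S^{-1}z)$, since $\det S>0$. Finally, $\D P$ is homogeneous of degree $n-1$ and $\D w=\D P+O(|z|^n)$. Hence $0$ is an isolated zero of $\D w$, with index $1-n\leq-1$.
\end{proof}

\section{Two-point comparison}\label{sec:two}

The main step is the following estimate, whose constants do not depend on $\epsilon$. It says that the cubes of the partial derivatives obey a Lipschitz bound, as they do for \eqref{eq-intro:aronsson}, if the coordinate axes are allowed to depend on the pair of points.

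\begin{theorem}\label{thm-two:main}
Let $v$ be an $\epsilon$-solution in a neighborhood of $\bar{B(z_0,r)}$, with $|\D v|\leq L$ on this disk. For each $z_1\in B(z_0,r)$ there is an orthonormal basis $e_1,e_2$ of $\RR^2$ such that
\begin{equation}\label{eq-two:cubes}
\big|\metric{\D v(z_1)}{e_i}^3-\metric{\D v(z_0)}{e_i}^3\big|\leq6L^3\,\frac{|z_1-z_0|}r,\qquad i=1,2.
\end{equation}
Consequently,
\begin{align}
\big|\D v(z_1)-\D v(z_0)\big| &\leq 5L\Big(\frac{|z_1-z_0|}r\Big)^{1/3}, \label{eq-two:gradient}\\
\big||\D v(z_1)|^2-|\D v(z_0)|^2\big| &\leq 7L^2\Big(\frac{|z_1-z_0|}r\Big)^{2/3}. \label{eq-two:norm}
\end{align}
\end{theorem}

We first write down the comparison solutions. Set
\[f(t)=t^3+3\epsilon t,\qquad G(\xi)=\big(f(\xi_1),-f(\xi_2)\big).\]
The function $f$ is an odd, increasing, analytic diffeomorphism of $\RR$. Thus $G$ is an orientation-reversing diffeomorphism of $\RR^2$ with $G(0)=0$. Since $|f(\xi_i)|\leq|\xi_i|\big(|\xi|^2+3\epsilon\big)$, we also have
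\begin{equation}\label{eq-two:G_bound}
|G(\xi)|\leq f(|\xi|).
\end{equation}

\begin{lemma}\label{lemma-two:model}
For all $a\in\RR^2$ and $\lambda\in\RR$, there is an $\epsilon$-solution $V$ in $\RR^2$ with
\[G\big(\D V(z)\big)=a+\lambda z.\]
\end{lemma}
\begin{proof}
Take the analytic function
\[V(x,y)=\int_0^xf^{-1}(a_1+\lambda s)\,ds-\int_0^yf^{-1}(a_2+\lambda s)\,ds.\]
Then $f(V_x)=a_1+\lambda x$ and $-f(V_y)=a_2+\lambda y$. Differentiating, we find
\[3(V_x^2+\epsilon)V_{xx}=\lambda,\qquad V_{xy}=0,\qquad3(V_y^2+\epsilon)V_{yy}=-\lambda,\]
so \eqref{eq-prelim:eq} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-two:main}] {\ }

We may assume $L>0$ and $z_1\ne z_0$. Since $\epsilon$ is arbitrary, \eqref{eq-prelim:scaling} reduces us to the case $z_0=0$ and $r=L=1$. Denote
\[B=B(1),\qquad\eta=\D v(0),\qquad\xi=\D v(z_1).\]

\textbf{Step 1.} Choice of axes. For a unit vector $e$, let $G_e$ be the map $G$ taken with respect to the basis $e,e^\perp$:
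\[G_e(\zeta)=f\big(\metric{\zeta}{e}\big)e-f\big(\metric{\zeta}{e^\perp}\big)e^\perp.\]
As $f$ is odd, we have $G_{e^\perp}=-G_e$. So the continuous function
\[e\mapsto\metric{G_e(\xi)-G_e(\eta)}{z_1^\perp}\]
takes opposite values at $e$ and $e^\perp$, and must vanish at some unit vector $e$. Rotate the coordinates so that this vector is $(1,0)$. Then
\begin{equation}\label{eq-two:parallel}
G(\xi)-G(\eta)=\lambda z_1\qquad\text{for some }\lambda\in\RR.
\end{equation}

\textbf{Step 2.} We claim that $|\lambda|\leq2f(1)$. Suppose not. Let $V$ be the $\epsilon$-solution from Lemma \ref{lemma-two:model} with
\[G\big(\D V(z)\big)=G(\eta)+\lambda z.\]
By \eqref{eq-two:parallel} and the injectivity of $G$, we have $\D V(0)=\eta$ and $\D V(z_1)=\xi$. Thus $0$ and $z_1$ are two distinct critical points of $V-v$ in $B$.

By \eqref{eq-two:G_bound} we have $|G(\eta)|\leq f(1)$, and hence
\[f(|\D V|)\geq|G(\D V)|\geq|\lambda|-f(1)>f(1)\qquad\text{on}\ \ \p B.\]
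So $|\D V|>1\geq|\D v|$ on $\p B$, and the fields $\D V-s\D v$, $0\leq s\leq1$, have no zeros there. Next, the map $z\mapsto G(\eta)+\lambda z$ has winding number $1$ along $\p B$, for either sign of $\lambda$, because $|G(\eta)|<|\lambda|$. Composing with $G^{-1}$, which fixes $0$ and reverses the orientation, changes the sign of the winding number. Therefore
\[\deg\big(\D(V-v),\p B\big)=\deg(\D V,\p B)=-1.\]
By Lemma \ref{lemma-prelim:index}, $V-v$ has at most one critical point in $B$. This contradiction proves the claim.

\vspace{3pt}

\textbf{Step 3.} Conclusion. For $s,t\in[-1,1]$ we have
\[|f(s)-f(t)|=|s^3-t^3|+3\epsilon|s-t|\geq(1+\epsilon)|s^3-t^3|.\]
Together with \eqref{eq-two:parallel} and $|\lambda|\leq2(1+3\epsilon)$, this gives $|\xi_i^3-\eta_i^3|\leq6|z_1|$ for $i=1,2$, which is \eqref{eq-two:cubes}. Finally, we apply to each coordinate the elementary inequalities
\[|s-t|^3\leq4|s^3-t^3|,\qquad|s^2-t^2|^{3/2}\leq|s^3-t^3|.\]
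Since $\sqrt2\cdot24^{1/3}<5$ and $2\cdot6^{2/3}<7$, we obtain \eqref{eq-two:gradient} and \eqref{eq-two:norm}.
\end{proof}

\section{\texorpdfstring{$C^{1,1/3}$}{C(1,1/3)} estimates for \texorpdfstring{$\infty$}{infinity}-harmonic functions}\label{sec:reg}

To pass to the limit in Theorem \ref{thm-two:main}, we need an interior gradient bound that is uniform in $\epsilon$. Such a bound is known \cite{Evans-Smart_2011}. It also follows from \eqref{eq-two:gradient} by a standard point selection, which we include.

\begin{lemma}\label{lemma-reg:gradient}
If $v$ is an $\epsilon$-solution in a neighborhood of $\bar{B(R)}$, then
\[|\D v(0)|\leq CR^{-1}\osc_{B(R)}v.\]
\end{lemma}
\begin{proof}
Assume $\D v(0)\ne0$, and let $z_0$ maximize $(R-|z|)\,|\D v(z)|$ over $\bar{B(R)}$. Set
\[r=\frac12\big(R-|z_0|\big)>0,\qquad\mu=|\D v(z_0)|>0.\]
On $\bar{B(z_0,r)}$ we have $R-|z|\geq r$, hence $|\D v|\leq2\mu$. Then \eqref{eq-two:gradient} gives
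\[|\D v-\D v(z_0)|\leq\mu/2\qquad\text{in}\ \ B(z_0,cr),\qquad\text{where}\ \ c=20^{-3}.\]
So $v$ increases by at least $cr\mu$ along the diameter of $B(z_0,cr)$ in the direction of $\D v(z_0)$. It follows that
\[R\,|\D v(0)|\leq2r\mu\leq2c^{-1}\osc_{B(R)}v.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intro:est}] {\ }

By Lemma \ref{lemma-prelim:approx}, there are $\epsilon_k$-solutions $v_k$ converging to $u$ uniformly in $B(7/4)$. Their oscillations $M_k$ over this disk satisfy $\lim M_k\leq M$. Lemma \ref{lemma-reg:gradient}, applied in disks of radius $1/8$, gives
\[|\D v_k|\leq CM_k\qquad\text{on}\ \ \bar{B(3/2)}.\]
For pairs of points in $B(1)$ at distance less than $1/2$, we use Theorem \ref{thm-two:main} with $r=1/2$. For the remaining pairs, the gradient bound suffices. We obtain
\[[\D v_k]_{1/3,B(1)}\leq CM_k,\qquad\big[|\D v_k|^2\big]_{2/3,B(1)}\leq CM_k^2.\]
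By Arzel\`a-Ascoli, a subsequence of $\D v_k$ converges uniformly in $B(1)$. Hence $u\in C^1(B(1))$, the limit is $\D u$, and the bounds above pass to \eqref{eq-intro:est}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intro:reg}] {\ }

For each disk $B(z_0,2r)\Subset\Omega$, apply Theorem \ref{thm-intro:est} to the bounded $\infty$-harmonic function $z\mapsto u(z_0+rz)$.
\end{proof}

\section{Uniform estimates for \texorpdfstring{$p$}{p}-harmonic functions}\label{sec:p}

Fix $p\in[2,\infty)$, and let $\gamma\in(1/3,1]$ be given by \eqref{eq-intro:gamma}. We deduce Theorem \ref{thm-intro:p} from the following counterpart of Theorem \ref{thm-two:main}.

\begin{theorem}\label{thm-p:main}
Let $u$ be $p$-harmonic in a neighborhood of $\bar{B(z_0,r)}$, with $|\D u|\leq L$ on this disk. Then
\begin{equation}\label{eq-p:main}
\big|\D u(z_1)-\D u(z_0)\big|\leq96L\Big(\frac{|z_1-z_0|}r\Big)^\gamma,\qquad\forall\,z_1\in B(z_0,r).
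\end{equation}
\end{theorem}

No regularization is needed here. Instead, we quote two facts:
\begin{enumerate}[label={(\alph*)}, topsep=1pt, itemsep=0pt]
\item A planar $p$-harmonic function lies in $C^1\cap W^{2,2}_{\loc}$, and is smooth where its gradient is nonzero \cite{Iwaniec-Manfredi_1989, Manfredi_1988}.
\item A continuous planar map $F\in W^{1,2}_{\loc}$ is called quasiregular if $|DF|^2\leq K\det DF$ a.e.\ for some constant $K>0$. Such a map has the form $\Phi\circ\chi$, where $\chi$ is an orientation-preserving homeomorphism and $\Phi$ is holomorphic \cite[Section 5.5]{Astala-Iwaniec-Martin}. By the argument principle, if $F$ is quasiregular near a closed disk $\bar B$ and has no zeros on $\p B$, then it has at most $\deg(F,\p B)$ zeros in $B$.
\end{enumerate}

Set $m=1/\gamma-1\in[0,2)$. From \eqref{eq-intro:gamma} we have $3(p-1)\gamma^2-p\gamma-1=0$, or equivalently,
\begin{equation}\label{eq-p:m}
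(m+2)(m+1)+(p-1)(m-2)=0.
\end{equation}
In this section, we let
\[G=\D h,\qquad h(\xi)=|\xi|^m\big(\xi_1^2-\xi_2^2\big).\]
Up to normalization, $h$ is the Legendre transform of the homogeneous solution responsible for the exponent $\gamma$ in \cite{Iwaniec-Manfredi_1989}. Note that $G\in C^1(\RR^2)$, and that $|G|\leq m+2\leq4$ on the closed unit disk.

\begin{lemma}\label{lemma-p:qr}
If $u$ is $p$-harmonic, $a\in\RR^2$ and $\lambda\in\RR$, then $F(z)=a+\lambda z-G(\D u(z))$ is quasiregular.
\end{lemma}
\begin{proof}
By (a), $F$ is continuous and lies in $W^{1,2}_{\loc}$, and $DF=\lambda I$ a.e.\ on $\{\D u=0\}$. At a point where $\D u=\rho e^{i\theta}\ne0$, we express all matrices in the orthonormal basis $e^{i\theta},ie^{i\theta}$. The $p$-Laplace equation states that $N=\D^2u$ satisfies
\begin{equation}\label{eq-p:trace}
(p-1)N_{11}+N_{22}=0.
\end{equation}
Since $h=\rho^{m+2}\cos2\theta$, its Hessian at $\D u$ is
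\[H=\rho^m\begin{pmatrix}(m+2)(m+1)\cos2\theta & -2(m+1)\sin2\theta\\ -2(m+1)\sin2\theta & (m-2)\cos2\theta\end{pmatrix}\ne0.\]
By \eqref{eq-p:m} we have $H_{11}+(p-1)H_{22}=0$. Hence $-\det H=(p-1)H_{22}^2+H_{12}^2\geq c_p|H|^2$ for a constant $c_p>0$, and $H^{-1}$ satisfies \eqref{eq-p:trace}. So the symmetric matrix $N=\lambda H^{-1}-\D^2u$ satisfies \eqref{eq-p:trace} as well, which likewise gives $-\det N\geq c_p|N|^2$. As $DF=HN$, we conclude that $\det DF\geq c_p^2|DF|^2$.
\end{proof}

\begin{lemma}\label{lemma-p:expansion}
We have $|G(\xi)-G(\eta)|\geq\frac1{12}|\xi-\eta|^{m+1}$ for all $\xi,\eta\in\RR^2$.
\end{lemma}
\begin{proof}
For $\xi\ne0$ and $t=\xi_1^2/|\xi|^2\in[0,1]$, direct differentiation gives
\[|\xi|^{-m}\p_{11}h(\xi)=2-m+m(8-m)t-2m(2-m)t^2\geq2-m+mt\geq2t^{m/2},\]
where we used $t^2\leq t$ and then the concavity of $t^{m/2}$. Thus $\p_{11}h\geq2|\xi_1|^m$, and by symmetry $-\p_{22}h\geq2|\xi_2|^m$. Put $\zeta=\xi-\eta$ and integrate along the segment from $\eta$ to $\xi$. The mixed derivatives cancel, and we get
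\[\begin{aligned}
\big\langle G(\xi)-G(\eta),(\zeta_1,-\zeta_2)\big\rangle
&=\int_0^1\big(\zeta_1^2\,\p_{11}h-\zeta_2^2\,\p_{22}h\big)(\eta+s\zeta)\,ds\\
&\geq2\sum_{i=1}^2\zeta_i^2\int_0^1|\eta_i+s\zeta_i|^m\,ds.
\end{aligned}\]
Each of the last integrals is at least $|\zeta_i|^m\int_{-1/2}^{1/2}|s|^m\,ds\geq|\zeta_i|^m/12$. The lemma follows, since $|\zeta_1|^{m+2}+|\zeta_2|^{m+2}\geq\frac12|\zeta|^{m+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-p:main}] {\ }

We may assume $z_0=0\ne z_1$ and $r=L=1$. Denote $\eta=\D u(0)$ and $\xi=\D u(z_1)$. Turning the axes by a right angle changes the sign of $h$. So, as in Step 1 of Theorem \ref{thm-two:main}, after a rotation we have $G(\xi)-G(\eta)=\lambda z_1$ for some $\lambda\in\RR$. The map
\[F(z)=G(\eta)+\lambda z-G(\D u(z))\]
vanishes at $0$ and $z_1$, and is quasiregular by Lemma \ref{lemma-p:qr}. If $|\lambda|>8$, then $|F-\lambda z|\leq8<|\lambda z|$ on $\p B(1)$. This gives $\deg(F,\p B(1))=1$, contradicting (b). Hence $|\lambda|\leq8$, and Lemma \ref{lemma-p:expansion} yields $|\xi-\eta|\leq(96|z_1|)^\gamma\leq96|z_1|^\gamma$.
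\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intro:p}] {\ }

Since $\gamma>1/3$, \eqref{eq-p:main} implies \eqref{eq-two:gradient} for $u$, with $96$ in place of $5$. The proof of Lemma \ref{lemma-reg:gradient} therefore applies to $u$, with $c=384^{-3}$. It gives $|\D u|\leq C\osc_{B(2)}u$ on $\bar{B(3/2)}$. The H\"older estimate follows from \eqref{eq-p:main} with $r=1/2$ for pairs of points at distance less than $1/2$, and from the gradient bound for the remaining pairs.
\end{proof}

\end{document}
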